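# Rational curves on smooth hypersurfaces: a linear bound in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbf P^n$ be any smooth hypersurface of degree $d$ with $n\ge 2d$. We prove, in every characteristic, that $X$ is separably rationally connected and that its spaces of rational curves of large degree are irreducible of the expected dimension. In characteristic zero the latter holds in every degree. In the same range we prove the Manin–Peyre asymptotic over $\mathbf F_Q(t)$, for $X$ defined over a large finite field $\mathbf F_Q$ of characteristic prime to $d$. Finally, we show that every smooth Fano $q$-bic hypersurface is separably rationally connected.

## 1. Introduction

A rational curve $f\colon\mathbf P^1\to X$ on a smooth projective variety is *free* if $f^*T_X$ is globally generated, and *very free* if $f^*T_X$ is ample. The variety is *separably rationally connected* (SRC) if it carries a very free curve [Ko].

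Let $q$ be a power of the characteristic $p$. A *$q$-bic hypersurface* is one with equation $\sum a_{ij}x_i^qx_j=0$, such as the Fermat hypersurface of degree $q+1$. Cheng [C1] studies the lines on $q$-bic threefolds. These lines are never free, and for $q>2$ they move in a family of excess dimension. In [C2] he presents that work as a step towards understanding spaces of rational curves on $q$-bics, which are the standard test case for two problems.

1. Is every smooth Fano hypersurface SRC?
2. When is the scheme $\operatorname{Mor}_e(\mathbf P^1,X)$ of degree $e$ maps irreducible, of the expected dimension $(n+1-d)e+n-1$, for *every* smooth $X\subset\mathbf P^n$ of degree $d$?

### Previous results

Kollár asked the first question for all smooth Fano varieties. Waldron and Witaszek [WW] recently gave a counterexample in characteristic $2$, but the question remains open for hypersurfaces [BMR, Question 1.1]. A general Fano hypersurface is SRC [Z]. Results for all smooth hypersurfaces assume $p>d$ or $p\ge d$ [ST, BMR], apart from quadrics, cubics, and quartics with $n\ge12$ [BMR]. On the Fermat hypersurface of degree $q+1$ in $\mathbf P^{q+1}$, a free curve has degree at least $q^{3/2}-q$, and none was known for $q\ge5$; see [Sh, BDENY, C2].

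In characteristic zero, the second problem is solved for general $X$ with $n\ge d+2$ [RY] and for cubics [CS]. For arbitrary smooth $X$, the circle method gives the range $n\ge2^{d-1}(2d-1)$ [BV, BS], and geometric methods give $d\le(n+e)/(e+1)$ [BR]. Hase-Liu [HL] recently reduced the number of variables in the function field circle method to a quadratic function of $d$. For Fermat hypersurfaces in large characteristic, Sawin [Sa] needs about $4d$ variables.

### New results

Throughout, $d\ge2$. The ground field is algebraically closed except in Theorem C.

**Theorem A.** *Let $X\subset\mathbf P^n$ be a smooth hypersurface of degree $d$, in any characteristic, with $n\ge2d$. Then $X$ is separably rationally connected. Moreover, there is $e_0$, depending only on $n$, such that for $e\ge e_0$ the scheme $\operatorname{Mor}_e(\mathbf P^1,X)$ is an irreducible normal local complete intersection of the expected dimension, and its general point is very free.*

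**Theorem B.** *Let $e\ge1$, and let $X\subset\mathbf P^n$ be a smooth hypersurface of degree $d$ in characteristic $0$ or $p>de$. If $n\ge2d-1$, then $\operatorname{Mor}_e(\mathbf P^1,X)$ is a reduced local complete intersection of the expected dimension. If $n\ge2d$, it is irreducible and normal.*

**Theorem C.** *Let $n\ge2d$. There is $Q_0(n)$ with the following property. For every prime power $Q\ge Q_0$ coprime to $d$, and every smooth hypersurface $X\subset\mathbf P^n_{\mathbf F_Q}$ of degree $d$,*
$$\#\operatorname{Mor}_e(\mathbf P^1,X)(\mathbf F_Q)=\bigl(\tau+O_{n,Q}(2^{-e})\bigr)\frac{Q^{(n+1-d)e+n}}{Q-1}.$$
*Here $\tau=\prod_v\tau_v>0$, where $v$ runs over the closed points of $\mathbf P^1$, $Q_v=Q^{\deg v}$, and*
$$\tau_v=(1-Q_v^{-1})\,\frac{\#X(\mathbf F_{Q_v})}{Q_v^{\,n-1}}.$$

**Theorem D.** *A smooth $q$-bic hypersurface in $\mathbf P^n$, $n\ge2$, is separably rationally connected if and only if $n\ge q+1$. If $n\ge q+1$ and $q\ge3$, it contains a free rational curve of degree $q(q-1)$.*

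The ranges in the dimension statements are optimal up to a small additive constant. For $d\ge3$, $p\nmid d$ and $n=2d-3$, the Fermat hypersurface contains a $\mathbf P^{d-2}$. Maps to it form a family of dimension $(d-1)e+d-2$, which exceeds the expected dimension for large $e$. The $2d+1$ variables of Theorem C are the square-root barrier of the circle method.

The first problem is not settled here for arbitrary hypersurfaces with $d\le n<2d$.

### Method

We study pairs $(f,\alpha)$, where $f$ is a curve and $\alpha$ is a functional annihilating the linearized equations at $f$. Each $d$ parameters of $\alpha$ can be made to force one vector coefficient of $f$ to vanish. Such a coefficient accounts for $n+1-d$ moduli, so the threshold is $n+1-d>d$.

Proposition 2.3 makes this precise by a weight degeneration. Lemma 4.2 is the corresponding statement for exponential sums. The use of Katz's estimates on the minor arcs is due to Pugin and Sawin; see [Sa].

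## 2. The variety of obstructions

Put $N=n+1$, and let $G$ be the equation of $X$ over the ground field $k$. Smoothness means that
$$G(x)=0\ \text{ and }\ \nabla G(x)=0\quad\Longrightarrow\quad x=0.\tag{2.1}$$

Let $P_m$ be the space of polynomials in $t$ of degree less than $m$. We identify it with the space of binary forms of degree $e=m-1$. Write $f\in P_m^N$ as $\sum f_it^i$ with $f_i\in k^N$.

Let $M_m\subset P_m^N$ be the cone defined by the $de+1$ coefficients of $G(f)$. Each of its components has dimension at least
$$\mu(m)=Nm-de-1=(N-d)m+d-1.$$
Let $M_m^\circ$ be the open set of tuples with no common zero on $\mathbf P^1$. Then $\operatorname{Mor}_e(\mathbf P^1,X)=M_m^\circ/\mathbf G_m$, and its expected dimension is $\mu(m)-1$.

For $m,b\ge1$, put $L=(d-1)(m-1)+b$. A functional $\alpha\in P_L^\vee$ has coordinates $\alpha_\nu=\alpha(t^\nu)$. For a set $I$ of indices, $k^I$ denotes the corresponding coordinate subspace. Define
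$$H(f,b)=\{\alpha\in P_L^\vee:\ \alpha(v\cdot\nabla G(f))=0\text{ for all }v\in P_b^N\},$$
$$Z(m,b)=\{(f,\alpha):f\in M_m,\ \alpha\in H(f,b)\}.$$
Write $h(f,b)=\dim H(f,b)$ and $z(m,b)=\dim Z(m,b)$.

The tangent space of $M_m$ at $f$ has dimension $\mu(m)+h(f,m)$. In particular, $M_m$ is smooth at $f$ if $h(f,m)=0$.

When $b$ increases by one, so does $L$. The rank of $v\mapsto v\cdot\nabla G(f)$ increases by at most $N$, and by at least one if $\nabla G(f)\ne0$. Hence
$$h(f,b)\le h(f,b+1)+N-1,\qquad z(m,b)\le z(m,b+1)+N-1,\tag{2.2}$$
$$h(f,b+1)\le h(f,b)\qquad\text{for }0\ne f\in M_m.\tag{2.3}$$
The second inequality in (2.2) follows from the first by stratifying $M_m$.

Writing $[t^\nu]$ for the coefficient of $t^\nu$, the equations of $Z(m,b)$ are
$$(E_\nu)\quad[t^\nu]G(f)=0,\qquad\qquad(E'_l)\quad\sum_\nu\alpha_\nu\,[t^{\nu-l}]\nabla G(f)=0\quad(0\le l<b).$$
They are preserved by the three scalings
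$$f\mapsto\lambda f,\qquad\alpha\mapsto\lambda\alpha,\qquad(f_i,\alpha_\nu)\mapsto(\lambda^{-i}f_i,\lambda^\nu\alpha_\nu).\tag{2.4}$$
Since $\mathbf G_m$ is connected, these scalings preserve every irreducible component.

For a subspace $H\subset P_L^\vee$, let $I(H)$ be the set of indices that occur as the first nonzero coordinate of an element of $H$. Then $|I(H)|=\dim H$. Under the third scaling, $H$ tends to $k^{I(H)}$ as $\lambda\to0$.

**Lemma 2.1.** *Suppose a subspace $H'\subset P_{L-1}^\vee$ contains $(\alpha_0,\dots,\alpha_{L-2})$ and $(\alpha_1,\dots,\alpha_{L-1})$ for every $\alpha\in H$. Then $I(H)$ is a union of at most $\dim H'-\dim H+2$ intervals of consecutive integers.*

*Proof.* If $I=I(H)$ has $j$ maximal intervals, then $|I\cup(I-1)|=|I|+j$. Every element of this union other than $-1$ and $L-1$ belongs to $I(H')$. ∎

**Lemma 2.2.** *Let $2\le b\le m$, and let $Y$ be a component of $Z(m,b)$. There is an interval $I$ such that*
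$$\{0\}\times k^I\subset Y\qquad\text{and}\qquad|I|\ge\frac{\dim Y-\mu(m)}{2(N+1)}.$$

*Proof.* Choose a general point $(f,\alpha)\in Y$, lying on no other component. Put $H=H(f,b)$ and $h=\dim H$. Since $\{f\}\times H$ is irreducible, it lies in $Y$.

If $f\ne0$, then (2.3) gives
$$\dim Y\le\dim_fM_m+h\le\mu(m)+2h.$$
If $f=0$, then $\dim Y\le h$, so the same bound holds.

Taking limits under the first and third scalings shows that $\{0\}\times k^{I(H)}\subset Y$. Apply Lemma 2.1 with $H'=H(f,b-1)$. By (2.2), $I(H)$ is a union of at most $N+1$ intervals. Take the longest one. ∎

**Proposition 2.3.** *Write $m=m_1+r+m_2$ and $b=b_1+r+b_2$, with $r,m_2,b_2\ge1$. Put*
$$\nu_0=(d-1)m_1+b_1,\qquad J=\{\nu_0,\ \nu_0+d,\ \dots,\ \nu_0+d(r-1)\}.$$
*Let $Y$ be a component of $Z(m,b)$ containing $\{0\}\times k^J$.*

1. *If $m_1,b_1\ge1$, then $\dim Y\le z(m_1,b_1)+z(m_2,b_2)+dr+d-1$.*
2. *If $m_1=b_1=0$, then $\dim Y\le z(m_2,b_2)+dr$.*

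*Proof.* Subtract $m_1$ from each index $i$, $b_1$ from each index $l$, and $\nu_0$ from each index of $\alpha$. Then $f$ is a Laurent polynomial, the equations keep their form, and $J=\{0,d,\dots,d(r-1)\}$.

*The degeneration.* Define
$$\varphi(i)=\sum_{j=-1}^r|i-j|,\qquad\tilde\varphi(\nu)=\sum_{j=-1}^r|\nu-dj|.$$
If $i_1+\dots+i_d=\nu$, the triangle inequality gives
$$\varphi(i_1)+\dots+\varphi(i_d)-\tilde\varphi(\nu)\ge0.\tag{2.5}$$
Equality holds exactly when $i_1,\dots,i_d$ all lie in one of the intervals
$$(-\infty,-1],\quad[-1,0],\quad\dots,\quad[r-1,r],\quad[r,\infty).$$
Call such a tuple *tight*.

Each monomial of $(E_\nu)$ is a product of coordinates of some $f_{i_1},\dots,f_{i_d}$, where the indices sum to $\nu$. Each monomial of $(E'_l)$ is some $\alpha_\nu$ times a product of coordinates of $f_{i_1},\dots,f_{i_{d-1}}$, where the tuple $(i_1,\dots,i_{d-1},l)$ sums to $\nu$.

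Substitute $\varepsilon^{\varphi(i)}f_i$ for $f_i$ and $\varepsilon^{-\tilde\varphi(\nu)}\alpha_\nu$ for $\alpha_\nu$. Multiply $(E_\nu)$ by $\varepsilon^{-\tilde\varphi(\nu)}$ and $(E'_l)$ by $\varepsilon^{\varphi(l)}$. Each monomial acquires the power of $\varepsilon$ given by the left side of (2.5). We obtain a family $Z_\varepsilon$ over $\mathbf A^1$. For $\varepsilon\ne0$ the fibre is isomorphic to $Z(m,b)$, and $Z_0$ is defined by keeping only the tight monomials.

Let $\alpha^*$ have coordinates $1$ on $J$ and $0$ elsewhere. The point $y=(0,\alpha^*)$ lies on every $Z_\varepsilon$. For $\varepsilon\ne0$ it corresponds to a point of $\{0\}\times k^J\subset Y$. Upper semicontinuity of the local dimension of fibres gives
$$\dim Y\le\dim_yZ_0.$$

*A slice of the special fibre.* Let $W\subset Z_0$ be cut out by $\alpha_\nu=\alpha^*_\nu$ for $-d<\nu<dr$. These are $dr+d-1$ equations in case 1 and $dr$ equations in case 2. It suffices to embed $W$ in $Z(m_1,b_1)\times Z(m_2,b_2)$, omitting the first factor in case 2.

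Fix $0\le l<r$. The only tight tuple with sum $dl$ is $(l,\dots,l)$. Thus $(E_{dl})$ becomes $G(f_l)=0$.

A tight tuple containing $l$ has sum $\nu$ with $|\nu-dl|<d$. In this range, $\alpha_\nu$ vanishes on $W$ unless $\nu=dl$. Thus $(E'_l)$ becomes $\nabla G(f_l)=0$. By (2.1),
$$f_0=\dots=f_{r-1}=0\qquad\text{at every point of }W.$$

The remaining coordinates form two groups:
$$(f_i,\alpha_\nu)_{i\le-1,\ \nu\le-d}\qquad\text{and}\qquad(f_i,\alpha_\nu)_{i\ge r,\ \nu\ge dr}.$$
In $(E_\nu)$ for $\nu\le-d$ and in $(E'_l)$ for $l\le-1$, the surviving monomials are exactly those whose tuples have all entries at most $-1$. After shifting indices, these are the equations of $Z(m_1,b_1)$. Likewise, the equations with $\nu\ge dr$ and $l\ge r$ are those of $Z(m_2,b_2)$. ∎

## 3. Proofs of Theorems A and B

### Proof of Theorem B

Assume $N\ge2d$. We show by induction that $z(m,m)=\mu(m)$. For $m=1$, the variety $Z(1,1)$ is the union of the affine cone over $X$ and a line, so it has dimension $N-1=\mu(1)$.

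Let $m\ge2$, and let $Y$ be a component of $Z(m,m)$ on which $\alpha$ is not identically zero. It is preserved by the action of $\mathrm{GL}_2$ on binary forms. By the assumption on the characteristic, powers of linear forms span the forms of degree $de$. Hence $Y$ has a point with $\alpha_0\ne0$.

Taking limits in (2.4) gives $\{0\}\times k^{\{0\}}\subset Y$. Proposition 2.3(2), with $r=1$, yields
$$\dim Y\le\mu(m-1)+d=\mu(m)-(N-2d).$$
It follows that the locus in $M_m$ where $h(f,m)>0$ has dimension at most $\mu(m)-(N-2d+1)$.

Thus $M_m$ is a complete intersection of dimension $\mu(m)$, smooth outside codimension $N-2d+1$. This completes the induction, and shows that $M_m$ is reduced. If $N>2d$, then $M_m$ is normal by Serre's criterion. A cone is connected, so $M_m$ is then irreducible. Finally, $M_m^\circ$ is nonempty, because $X$ contains a line and hence multiple covers of every degree. ∎

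### Arbitrary characteristic

In characteristic $p$, the functional $\alpha$ may annihilate every power of a linear form, and the conclusion of Theorem B fails for lines on $q$-bics with $q>2$. We use Lemma 2.2 to show that any excess dimension grows sublinearly.

Fix $N>2d$. Put $\beta=1-1/N$ and $b(m)=\lceil\beta m\rceil$. Define
$$x(m)=\max\bigl(z(m,b(m))-(N-d)m\bigr),$$
where the maximum is over all algebraically closed fields and all smooth hypersurfaces of degree $d$ in $\mathbf P^{N-1}$. Counting coordinates gives $0\le x(m)\le2dm$.

**Proposition 3.1.** $x(m)=o(m)$.

*Proof.* Suppose that $\theta=\limsup x(m)/m$ is positive. Let $m$ tend to infinity along a sequence with $x(m)/m\to\theta$. Choose $X$ and a component $Y$ of $Z(m,b(m))$ attaining $x(m)$.

Let $I=[a,a+\ell)$ be the interval given by Lemma 2.2, and put $r=\lfloor\ell/(4d)\rfloor$. There is a constant $c>0$ such that $r\ge cm$ for all large $m$ in the sequence.

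The function $g(j)=(d-1)j+b(j)$ vanishes at $0$ and has increments $d-1$ or $d$. Let $m_1$ be the least positive integer with $g(m_1)\ge a$. Put
$$b_1=b(m_1),\qquad m_2=m-m_1-r,\qquad b_2=b(m)-b_1-r.$$
We check the hypotheses of Proposition 2.3(1).

Since $a\le\nu_0=g(m_1)\le a+d$ and $dr<\ell$, we have $J\subset I$. Also $g(m)=L+d-1\ge a+\ell+d-1$, so $d(m-m_1)\ge\ell-1$. Hence $m-m_1\ge4r$. This gives
$$m_2\ge3r,\qquad b_2>\beta(m-m_1)-1-r\ge r-1,$$
so $m_2$ and $b_2$ are positive.

The definition of $b$ also gives $0\le b(m_2)-b_2\le r/N+2$. By (2.2),
$$z(m_2,b_2)\le z(m_2,b(m_2))+(N-1)(r/N+2).$$
Proposition 2.3(1) now yields
$$\begin{aligned}
x(m)&\le x(m_1)+x(m_2)-(N-2d)r+\frac{N-1}{N}\,r+3N\\
&\le x(m_1)+x(m_2)-\frac{cm}{N}+3N.
\end{aligned}$$

Choose $0<\eta<c/N$. There is a constant $C$ with $x(j)\le(\theta+\eta)j+C$ for all $j$. Therefore
$$x(m)\le(\theta+\eta-c/N)m+2C+3N,$$
which contradicts $x(m)/m\to\theta$. ∎

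### Proof of Theorem A

For $f\in M_m^\circ$, define the vector bundle $E_f$ on $\mathbf P^1$ by
$$0\to E_f\to\mathcal O(e)^N\xrightarrow{\ \nabla G(f)\ }\mathcal O(de)\to0.\tag{3.1}$$
The Euler sequence gives $f^*T_X=E_f/\mathcal O$. Moreover $h(f,b)=h^1(E_f(b-m))$.

If $E_f$ is ample, then $f$ is very free and $M_m$ is smooth of dimension $\mu(m)$ at $f$. Otherwise $E_f$ has a summand of degree at most $0$, so
$$h(f,b(m))\ge m-b(m)-1\ge m/N-2.$$
The locus of such $f$ therefore has dimension at most $(N-d)m+x(m)-m/N+2$. By Proposition 3.1, this is at most $\mu(m)-2$ for $m\ge m_0$, where $m_0$ depends only on $N$. In particular, $\dim M_m^\circ\le\mu(m)$ for $m\ge m_0$.

Now consider the nonzero tuples whose greatest common divisor, as a binary form, has degree $j\ge1$. They form a set of dimension at most $j+\dim M^\circ_{m-j}$. Note that $N-d\ge3$.

- If $m-j\ge m_0$, this dimension is at most $\mu(m)-j(N-d-1)\le\mu(m)-2$.
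- If $m-j<m_0$, it is at most $m+Nm_0$, which is at most $\mu(m)-2$ for large $m$.

So for large $m$, outside a subset of dimension at most $\mu(m)-2$, the scheme $M_m$ is smooth of dimension $\mu(m)$ and parametrizes very free curves. It is nonempty, and each component has dimension at least $\mu(m)$. Hence it is a normal complete intersection. Being a cone, it is connected, and therefore irreducible. Its general point is a very free curve. ∎

## 4. Proof of Theorem C

Now $G$ is defined over $\mathbf F_Q$, $k=\overline{\mathbf F}_Q$, $p\nmid d$ and $N>2d$. By Euler's identity and (2.1), $\nabla G(x)=0$ implies $x=0$.

Fix a nontrivial additive character $\psi$ of $\mathbf F_Q$. For $\alpha\in P_{de+1}^\vee(\mathbf F_Q)$, put
$$s(\alpha)=Q^{-Nm}\sum_{f\in P_m^N(\mathbf F_Q)}\psi\bigl(\alpha(G(f))\bigr).$$
Orthogonality of characters gives
$$\#M_m(\mathbf F_Q)=Q^{\mu(m)}\sum_\alpha s(\alpha).\tag{4.1}$$

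For $\alpha$ over any extension field, the critical locus of the form $f\mapsto\alpha(G(f))$ is the cone
$$V_\alpha=\{f\in P_m^N:\ \alpha(t^l\,\nabla G(f))=0\text{ for }0\le l\le e\}.$$
Let $\kappa(\alpha)$ be its codimension.

We use the following theorem of Katz [K1, Theorem 4], with the Betti number bounds of [K2]; see also [Sa]. If $F$ is a form of degree $d$ prime to $p$ in $M$ variables over $\mathbf F_Q$, and its critical locus has codimension $\kappa$, then
$$\Bigl|\sum_{x\in\mathbf F_Q^M}\psi(F(x))\Bigr|\le B^MQ^{M-\kappa/2},$$
where $B$ depends only on $d$. Thus
$$|s(\alpha)|\le B^{Nm}Q^{-\kappa(\alpha)/2}.\tag{4.2}$$

Say that $\alpha$ *factors through* an effective divisor $D$ on $\mathbf P^1_{\mathbf F_Q}$ if it annihilates the forms of degree $de$ that vanish on $D$. Call $\alpha$ *major* if it factors through a divisor of degree at most $e$, and *minor* otherwise.

### Minor arcs

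We repeatedly use the fact that a closed cone meeting a linear subspace only at the origin has codimension at least the dimension of that subspace.

**Lemma 4.1.** *If $\alpha$ is minor, then $\kappa(\alpha)\ge N\lfloor m/(3(d-1))\rfloor$.*

*Proof.* Let $H\subset P_{(d-1)e+1}^\vee$ consist of the functionals $u\mapsto\alpha(cu)$ with $c\in P_m$. Since $\alpha$ is minor, $\dim H=m$. The analogous space $H'\subset P_{(d-1)e}^\vee$, with $c\in P_{m+1}$, has dimension at most $m+1$.

By Lemma 2.1, $I(H)$ contains an interval of length at least $m/3$. So the set $S=\{i:(d-1)i\in I(H)\}$ has at least $\lfloor m/(3(d-1))\rfloor$ elements.

Let $f\ne0$ involve only the powers $t^i$ with $i\in S$, and let $i$ be its degree. Choose $\gamma\in H$ whose first nonzero coordinate has index $(d-1)i$. Then
$$\gamma(\nabla G(f))=\gamma_{(d-1)i}\,\nabla G(f_i)\ne0,$$
so $f\notin V_\alpha$. ∎

A pointwise bound of this size leads by itself to quadratically many variables; compare [HL]. The linear range comes from the next lemma, which shows that few $\alpha$ have a large critical locus.

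**Lemma 4.2.** *Let $A\subset P_{de+1}^\vee$ be an irreducible closed subvariety with generic point $\alpha$. Then*
$$\dim A\le\frac dN\,\kappa(\alpha)+d^2.$$

*Proof.* Call $\nu$ a *pivot* if $\alpha_\nu$ is transcendental over $k(\alpha_0,\dots,\alpha_{\nu-1})$. There are exactly $\dim A$ pivots.

Write each $\nu\in[0,de]$ as $di+c$ with $0\le c<d$. At most $d^2$ indices have $i+c>e$. So for some fixed $c$ there are $i_1<\dots<i_r\le e-c$, with
$$r\ge(\dim A-d^2)/d,$$
such that each $\nu_j=di_j+c$ is a pivot.

We claim that for each $j\le r$ the system
$$\alpha\bigl(t^{i_a+c}\,\nabla G(x_1t^{i_1}+\dots+x_jt^{i_j})\bigr)=0\qquad(1\le a\le j)\tag{$*_j$}$$
has only the zero solution in vectors $x_1,\dots,x_j$ over $\overline{k(A)}$. We argue by induction, the case $j=0$ being trivial.

The system involves only $\alpha_0,\dots,\alpha_{\nu_j}$. The coordinate $\alpha_{\nu_j}$ occurs only in the last equation, in the term $\alpha_{\nu_j}\nabla G(x_j)$. Replace it by a parameter $y\in\mathbf P^1_K$, where $K=k(\alpha_0,\dots,\alpha_{\nu_j-1})$. The equations are homogeneous in $(x_1,\dots,x_j)$, so the parameters admitting a nonzero solution form a closed subset of $\mathbf P^1_K$.

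At $y=\infty$, the last equation is $\nabla G(x_j)=0$, which forces $x_j=0$. The other equations then become $(*_{j-1})$. By induction, the closed subset omits $\infty$. It is therefore finite and consists of points algebraic over $K$. Since $\nu_j$ is a pivot, it does not contain $\alpha_{\nu_j}$. This proves the claim.

Taking $j=r$ shows that $V_\alpha$ meets a subspace of dimension $Nr$ only at the origin. Hence $\kappa(\alpha)\ge Nr$. ∎

**Lemma 4.3.** *For $0\le j\le Nm$, the number of $\mathbf F_Q$-rational $\alpha$ with $\kappa(\alpha)=j$ is at most $d^{Nm}Q^{dj/N+d^2}$.*

*Proof.* The variety $\Gamma=\{(\alpha,f):f\in V_\alpha\}$ is defined by $Nm$ equations of degree at most $d$. Let $\Lambda\subset P_m^N$ be a general affine subspace of dimension $j$ over $k$. It meets $V_\alpha$ for each of the finitely many $\alpha$ being counted. These $\alpha$ therefore lie in the closure $T$ of the projection of $\Gamma\cap\{f\in\Lambda\}$ to $P_{de+1}^\vee$.

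Let $\Gamma_1$ be a component of $\Gamma$, and let $A$ be the closure of its projection. Let $\kappa$ be the value of $\kappa(\cdot)$ at the generic point of $A$. Then $\dim\Gamma_1\le\dim A+Nm-\kappa$. Since $\Lambda$ is general,
$$\dim\bigl(\Gamma_1\cap\{f\in\Lambda\}\bigr)\le\dim A+j-\kappa.$$
The projection of this intersection also lies in $A$. By Lemma 4.2 and $d\le N$, its dimension is at most
$$\dim A+\min(0,j-\kappa)\le dj/N+d^2.$$
Thus $\dim T\le dj/N+d^2$.

By Bézout's inequality, and because linear projection does not increase degree [He], the degrees of the components of $T$ sum to at most $d^{Nm}$. An irreducible affine $k$-variety of dimension $a$ and degree $\delta$ has at most $\delta Q^a$ points with coordinates in $\mathbf F_Q$. This follows by induction on $a$, slicing along a nonconstant coordinate. The lemma follows. ∎

Combining (4.2) with Lemmas 4.1 and 4.3 gives
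$$\sum_{\alpha\text{ minor}}|s(\alpha)|\le(Nm+1)(Bd)^{Nm}\,Q^{\,d^2-(N/2-d)\lfloor m/(3(d-1))\rfloor}.\tag{4.3}$$
Since $N>2d$, this is $O_{n,Q}(2^{-e})$ once $Q$ is large in terms of $n$.

### Major arcs

This part is standard. For an effective divisor $D$, put
$$u(D)=Q^{-(N-1)\deg D}\,\#\{f\in H^0(\mathcal O_D)^N:G(f)=0\}.$$
Define $a(D)$ by $u(D)=\sum_{D'\le D}a(D')$. Both functions are multiplicative on divisors with disjoint supports.

If $\deg D\le e$, orthogonality shows that $u(D)$ is the sum of $s(\alpha)$ over the $\alpha$ that factor through $D$. If $\alpha$ factors through two divisors of degree at most $e$, it factors through their greatest common divisor, because $2e\le de+1$. So each major $\alpha$ has a unique minimal divisor of degree at most $e$, and
$$\sum_{\alpha\text{ major}}s(\alpha)=\sum_{\deg D\le e}a(D).\tag{4.4}$$

Fix a closed point $v$, and write $u_j=u(jv)$ and $a_j=a(jv)$. Solutions that are nonzero modulo $v$ contribute $\tau_v$ to $u_j$, by Hensel's lemma. Counting the others gives
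$$u_0=1,\qquad u_j=\tau_v+Q_v^{j-N}\ \ (1\le j\le d),\qquad u_j=\tau_v+Q_v^{d-N}u_{j-d}\ \ (j\ge d).$$
Deligne's estimate for the smooth hypersurface $X$ gives $a_1=O_n(Q_v^{1-N/2})$. The formulas above give $|a_j|\le Q_v^{j-N}$ for $2\le j\le d$, and $a_j=Q_v^{d-N}a_{j-d}$ for $j>d$. Since $N\ge2d+1\ge5$,
$$\sum_{j\ge1}|a_j|\,Q_v^{j/4}=O_n(Q_v^{-5/4}).$$
Hence $\sum_D|a(D)|Q^{(\deg D)/4}$ converges. So (4.4) equals $\mathfrak S+O_{n,Q}(Q^{-e/4})$, where
$$\mathfrak S=\prod_v\lim_{j\to\infty}u_j=\prod_v\frac{\tau_v}{1-Q_v^{d-N}}=\frac{\tau}{(1-Q^{d-N})(1-Q^{d-N+1})}.$$
Each $\tau_v$ is positive by the Chevalley–Warning theorem, and $\tau_v=1+O_n(Q_v^{-3/2})$. Thus $\tau>0$.

Put $R_m=\#M_m(\mathbf F_Q)$, and take $Q_0\ge16$. By (4.1), (4.3) and (4.4),
$$R_m=Q^{\mu(m)}\bigl(\mathfrak S+O_{n,Q}(2^{-e})\bigr).$$
The zeta function of $\mathbf P^1$ is $1/((1-T)(1-QT))$. Removing common factors by Möbius inversion gives, for $m\ge3$,
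$$\#M_m^\circ(\mathbf F_Q)=R_m-(Q+1)R_{m-1}+QR_{m-2}=Q^{\mu(m)}\bigl(\tau+O_{n,Q}(2^{-e})\bigr).$$
Dividing by $Q-1$ proves Theorem C. ∎

## 5. Proof of Theorem D

If $n\le q$, then $K_X$ is nef, so $X$ has no free rational curve. Suppose $n\ge q+1$.

If $q=2$, then $X$ has a smooth cubic surface as a linear section. A very free curve on this rational surface is very free on $X$, because the normal bundle is ample.

Let $q\ge3$. By Tian's theorem [T], a smooth Fano complete intersection of dimension at least $3$ that contains a free rational curve is SRC. It therefore suffices to construct a free curve of degree $e=q(q-1)$.

All smooth $q$-bics in $\mathbf P^n$ are projectively equivalent [C3]. We may take
$$G=X_0^qX_1+X_1^qX_2+X_2^qX_0+\langle W,W\rangle+\sum_jY_j^{q+1}.$$
Here $W=(W_1,\dots,W_{q-1})$, $\langle a,b\rangle=\sum a_i^qb_i$, and there are $n-q-1$ variables $Y_j$.

**The curve.** Since $q-1\ge2$, the space $k^{q-1}$ has a basis $(v_a)_{a\in\mathbf F_q^\times}$ with $\langle v_a,v_a\rangle=0$. Let $u\in P_{q-1}^{\,q-1}$ be the vector polynomial with $u(a)=v_a$ for all $a$. Its coordinates form a basis of $P_{q-1}$. Hence there is a constant vector $\omega$ with $\langle\omega,u\rangle=1$.

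Put $y=t^{q-1}-1$, which divides $\langle u,u\rangle$. For $\lambda\in k$, set
$$w=u+\lambda y\,\omega,\qquad x=-\langle w,w\rangle/y.$$
Then $x$ is a polynomial of degree at most $e$. Define $f$ by
$$X_0=x,\qquad X_1=y^q,\qquad W_i=w_i^q,\qquad X_2=Y_j=0.$$
We have $G(f)=(xy+\langle w,w\rangle)^q=0$.

The polynomials $y,w_1,\dots,w_{q-1}$ form a basis of $P_q$. Their $q$-th powers therefore span
$$U=\operatorname{span}(1,t^q,\dots,t^{q(q-1)}).$$
In particular, $f$ has no base points and has degree $e$. Expanding $\langle w,w\rangle$ gives
$$x\equiv-\langle u,u\rangle/y-\lambda^qy^{q-1}\pmod U.\tag{5.1}$$

**Freeness.** Let $\mathcal K=\ker(f\colon\mathcal O^N\to\mathcal O(e))$. The partial derivatives of $G$ are the $q$-th powers of the coordinates, in some order. So the bundle in (3.1) is
$$E_f\cong(\mathrm{Fr}^*\mathcal K)(e),$$
where $\mathrm{Fr}$ is the $q$-power Frobenius. This identity was observed by Shen [Sh].

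It suffices to prove that $H^1(\mathcal K(q-2))=0$. Then every summand of $\mathcal K$ has degree at least $-(q-1)$, so $E_f$ and its quotient $f^*T_X$ are globally generated. The required vanishing says that
$$U\cdot P_{q-1}+x\cdot P_{q-1}=P_{q^2-1}.$$

Define a linear map on $P_{q^2-1}$ by
$$\mathcal C\Bigl(\sum_jc_jt^j\Bigr)=\sum_{i=0}^{q-2}c_{qi+q-1}\,t^{qi}.$$
Its kernel is $U\cdot P_{q-1}$, and its image has dimension $q-1$. We must show that the map $A\mapsto\mathcal C(xA)$, from $P_{q-1}$ to this image, is an isomorphism.

By (5.1), its determinant is a polynomial in $\lambda^q$. The coefficient of $(\lambda^q)^{q-1}$ is, up to sign, the determinant of $A\mapsto\mathcal C(y^{q-1}A)$. On the basis $A_a=y/(t-a)$, $a\in\mathbf F_q^\times$, we have
$$\mathcal C(y^{q-1}A_a)=\mathcal C\bigl(A_a^q\,(t-a)^{q-1}\bigr)=A_a^q.$$
These images are linearly independent. The determinant is therefore a nonzero polynomial in $\lambda$, and $f$ is free for all but finitely many $\lambda$. ∎
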